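\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hd}{\mathcal{H}^{d}}
\newcommand{\ub}{\overline{u}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Blow-up analysis in higher dimensions]{Blow-up analysis for the Liouville equation in higher dimensions: Local mass and stationary varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the plane, solutions of $-\Delta u=Ve^u$ with bounded mass concentrate at finitely many points and satisfy a $\sup+\inf$ inequality. In this article we prove the counterparts of these facts in every dimension $n\ge3$. We assume only that $\log V$ is bounded and Lipschitz and that $u$ stays at bounded $L^1$ distance from a constant $c$. For Dirichlet and periodic problems the latter follows from a bound on the mass. We show that the local Dirichlet energy is at most $C(1+|c|)$. It follows that either no mass concentrates, or all of it concentrates on the support of a stationary rectifiable varifold of codimension two, with density bounded below by a dimensional constant strictly larger than $4\pi$. No energy bound, Morrey bound or symmetry is assumed.
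\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

This article is concerned with the concentration of classical solutions to
\begin{equation}\label{eq}
-\Delta u=Ve^{u}\quad\text{in}\quad\Omega\subseteq\R^n,\qquad n\ge3,
\end{equation}
where $\Omega$ is a bounded domain and $V$ is a positive Lipschitz function. Equation \eqref{eq} describes a self-gravitating isothermal gas in equilibrium, and it is the local form of the Gelfand problem and of the mean field equation. We call $Ve^u\,dx$ the mass of the solution.

For $n=2$ the theory is classical. Brezis--Merle \cite{BM} proved that a blow-up sequence of bounded mass concentrates at finitely many points, each carrying mass at least $4\pi$. Shafrir \cite{Sh} and Brezis--Li--Shafrir \cite{BLS} obtained inequalities of $\sup+\inf$ type. Li--Shafrir \cite{LS} showed that the local masses are multiples of $8\pi$, and Li \cite{Li} described the blow-up profile when the boundary oscillation is bounded.

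Much less is known for $n\ge3$, where the equation is supercritical. Bartolucci--Leoni--Orsina \cite{BLO} carried out a blow-up analysis under a Morrey type bound and a further monotonicity condition. Da Lio \cite{DL} proved partial regularity of stationary weak solutions for $n=3$. Da Lio--Hyder \cite{DH} studied sequences of such solutions with bounded mass and \emph{bounded Dirichlet energy}, and Fu--Wang--Wang--Wu \cite{FWWW} recently extended their analysis to all dimensions. When the Dirichlet energy is bounded, $e^u$ is locally bounded in $L\log L$, so the mass does not concentrate. The phenomenon of Brezis--Merle therefore lies outside the scope of these two works.

Concentration does occur. Let $x=(p,z)\in\R^{n-2}\times\R^2$. The planar bubbles
\begin{equation}\label{bubble}
u_k(p,z)=\log\frac{8k^2}{(1+k^2|z|^2)^2}
\end{equation}
solve \eqref{eq} with $V=1$ and concentrate on $\{z=0\}$. For rotationally symmetric problems, which reduce to the plane, the location of the blow-up was studied by Ye--Zhou \cite{YZ} and Wei--Ye--Zhou \cite{WYZ}. Agudelo--Pistoia \cite{AP} constructed symmetric steady states of the Keller--Segel system which concentrate on $(n-2)$-dimensional minimal submanifolds of the boundary. These results lead to the following question: \emph{without symmetry and without an energy bound, must the mass concentrate on a minimal set of codimension two?} As far as we know, this has remained open even for $n=3$.

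We answer the question for solutions which satisfy, for some $\Lambda\ge1$,
\begin{equation}\label{hyp}
\begin{cases}
(i): & |\log V|+|\nabla\log V|\le\Lambda\quad\text{in}~\Omega,\\
(ii): & \|u-c\|_{L^1(\Omega)}\le\Lambda\quad\text{for some}~c\in\R.
\end{cases}
\end{equation}
Condition (ii) bounds the mass on compact sets and plays the role of the oscillation condition in \cite{Li}. For Dirichlet and periodic problems it follows from a bound on the total mass. The constant $c$ is bounded from above, but it may tend to $-\infty$. Our first result is an integral form of the $\sup+\inf$ inequality.

\begin{theorem}\label{T1}
Let $u$ be a solution of \eqref{eq} satisfying \eqref{hyp}, and let $K\subseteq\Omega$ be compact. Then
\begin{equation*}
\int_K|\nabla u|^2\,dx+\int_KVe^uu_+\,dx\le C(1+|c|),
\end{equation*}
where $C$ depends only on $n,\Lambda,K$ and $\Omega$.
\end{theorem}

From now on $d=n-2$ and $\omega$ is the volume of the unit ball of $\R^d$, so that $|\mathbb{S}^{n-1}|=2\pi\omega$. The second result is the Brezis--Merle alternative in higher dimensions.

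\begin{theorem}\label{T2}
There is a constant $\theta_n\in(4\pi,8\pi]$, depending only on $n$, with the following property. Let $(u_k,V_k,c_k)$ satisfy \eqref{eq} and \eqref{hyp} with a fixed $\Lambda$. Then, along a subsequence, one of the following holds.
\begin{enumerate}[(a)]
\item $c_k$ is bounded, $u_k$ is bounded in $H^1_{\rm loc}(\Omega)$, and $V_ke^{u_k}$ converges in $L^1_{\rm loc}(\Omega)$.
\item $c_k\to-\infty$, and there is a relatively closed, possibly empty, $d$-rectifiable set $\Sigma\subseteq\Omega$ such that
\begin{equation*}
V_ke^{u_k}dx\rightharpoonup\theta\,\Hd\llcorner\Sigma,\qquad
\frac{|\nabla u_k|^2}{|c_k|}dx\rightharpoonup\Theta\,\Hd\llcorner\Sigma,\qquad \theta_n\le\theta\le\Theta.
\end{equation*}
The function $\Theta$ is locally bounded, and the rectifiable varifold with support $\Sigma$ and multiplicity $\Theta$ is stationary in $\Omega$. The set $\Sigma$ is the blow-up set of $u_k$, and $u_k-c_k$ is locally bounded in $\Omega\setminus\Sigma$.
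\end{enumerate}
\end{theorem}

By Allard's theorem \cite[\S8]{All}, a dense relatively open subset of $\Sigma$ is a smooth minimal submanifold. For $n=3$ this subset consists of straight segments. For the Gelfand problem we obtain

\begin{corollary}\label{C1}
Let $\Omega$ be smooth, let $h$ be positive and Lipschitz on $\overline\Omega$, and suppose that
\begin{equation*}
-\Delta v_k=\lambda_khe^{v_k}~\text{in}~\Omega,\qquad v_k=0~\text{on}~\partial\Omega,\qquad\lambda_k\to0^+,\qquad\lambda_k\int_\Omega he^{v_k}dx\le C.
\end{equation*}
Then Theorem \ref{T2}-(b) holds for $u_k=v_k+\log\lambda_k$ and $c_k=\log\lambda_k$. No nonempty relatively open subset of $\Sigma$ is compact. In particular, interior blow-up never takes place at an isolated point or along an isolated closed submanifold.
\end{corollary}

\begin{rmk}
The linear growth in Theorem \ref{T1} is attained by \eqref{bubble}. The integrals cannot be replaced by $\sup_Ku$. Indeed, the blow-downs of the entire radial solution of $-\Delta u=e^u$ converge to $\log(2d/|x|^2)$, see \cite{JL}, so their supremum diverges while $c$ stays bounded.
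\end{rmk}

\begin{rmk}
Our results are interior results. We do not determine $\theta_n$, and we do not claim that $\theta$ is quantized.
\end{rmk}

\begin{rmk}
Stationary varifolds of codimension two also arise from the Ginzburg--Landau equation \cite{AS,BBO,LR}, where a logarithmic energy bound is a hypothesis. Here the bound is a conclusion, and it is the main difficulty. Formally, a filament of density $\theta$ and thickness $\ep$ has energy $\frac{\theta^2}{2\pi}|\log\ep|$ per unit area, while $|c|\approx(\frac{\theta}{2\pi}-2)|\log\ep|$. This explains why Theorem \ref{T1} needs the \emph{strict} inequality $\theta_n>4\pi$. In the plane such a gap comes from the monotonicity of the mass of a disk in its radius. For $n\ge3$ the scale invariant mass of a ball is not monotone.
\end{rmk}

Theorem \ref{T2} also gives an a priori estimate for the mean field equation. Let $M$ be a flat $n$-torus with injectivity radius $i_M$, let $h$ be a positive Lipschitz function on $M$, and consider
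\begin{equation}\label{mf}
-\Delta v=\rho\left(\frac{he^v}{\int_Mhe^v}-\frac1{|M|}\right),\qquad\int_Mv=0.
\end{equation}

\begin{theorem}\label{T3}
Suppose that $\rho_0<\theta_n\,\omega\,i_M^{d}$. Then the solutions of \eqref{mf} with $0<\rho\le\rho_0$ form a bounded subset of $H^1(M)$.
\end{theorem}

For $n=3$ this covers all $\rho\le4\pi\ell$, where $\ell$ is the length of a shortest closed geodesic.

We now indicate the ideas of the proofs and their origin. We follow the quantity $\ub(r)+2\log r$ through the scales and couple it with the local Pohozaev identity, as is done in the planar analysis of fast and slow decay \cite{LS,LWZ,CWYZ}. For $V=1$ the monotonicity formula of Lemma \ref{Lpoh} is the one used in \cite{DL,DH,FWWW}. We pass to varifolds through the stress-energy tensor, as in \cite{AS,BBO}. The new step is the proof that $\theta_n>4\pi$. We take a flat configuration of least density and select the transversal two-plane through a minimum point of the potential of the projected mass. This choice gives a sharp bound for the mass at all scales at once. A classification result for stationary varifolds then lets us follow the filament along the two-plane down to its core, and there a density at most $4\pi$ forces the two-plane to carry too much mass. The classification result uses weighted monotonicity in the manner of De Philippis--Gasparetto--Schulze \cite{DGS}, but assumes no lower bound on the multiplicity.

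The article is arranged as follows. Section \ref{S2} contains the basic estimates for spherical averages and the Pohozaev identity. In Section \ref{S3} we compare the energy with the mass. In Section \ref{S4} we study the limit measures and define $\theta_n$, and in Section \ref{S5} we prove that $\theta_n>4\pi$. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S6}, and the applications in Section \ref{S7}. The appendix contains the classification result.

We write $B_r=B_r(0)$, $P=\R^d\times\{0\}$, and $(u)_B$ for the mean of $u$ on $B$. Balls in $\R^d$ and $\R^2$ carry a superscript. Unless stated otherwise, constants depend only on $n$. We pass to subsequences without changing notation.

\section{Spherical averages and Pohozaev identity}\label{S2}

Until the proof of Theorem \ref{T1} we assume that
\begin{equation}\label{norm}
|\log V|+|\nabla\log V|\le1,
\end{equation}
that all radii are at most $8$, and that the closed balls which appear lie in the domain of $u$. The \emph{rescaling} of $u$ at $(x,r)$, where $r\le1$, is $u(x+r\,\cdot)+2\log r$. Rescaling preserves \eqref{eq} and \eqref{norm}. Condition (i) of \eqref{hyp} reduces to \eqref{norm} on $B_8$ if we replace $(u,V)$ by $(u+\log V(x),V/V(x))$ and rescale at $(x,r)$ with $9\Lambda r\le1$.

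Let $f=Ve^u$ and $\mu=f\,dx$, and let $\ub(x,r)$ be the mean of $u$ on $\partial B_r(x)$. We use the scale invariant quantities
\begin{gather*}
\sigma(x,r)=\frac{\mu(B_r(x))}{2\pi\omega r^d},\qquad
E(x,r)=\frac1{2\pi\omega r^d}\int_{B_r(x)}|\nabla u|^2,\qquad
\gamma(x,r)=r^{1-n}\int_{B_r(x)}|\nabla u|,\\
w(x,r)=\ub(x,r)+2\log r,\qquad D(x,r)=u(x)-\ub(x,r).
\end{gather*}
A dot stands for $r\partial_r$. With the Newton kernel $\Phi(r)=r^{-d}/(2\pi\omega d)$, we have
\begin{equation}\label{ode}
\dot w=2-\sigma,\qquad D(x,r)=\int_0^r\sigma(x,s)\frac{ds}s=\int_{B_r(x)}\big(\Phi(|y-x|)-\Phi(r)\big)f(y)\,dy\ge0.
\end{equation}

\begin{lemma}\label{Lel}
The following estimates hold.
\begin{enumerate}[(a)]
\item $\sigma(x,r)\le C\gamma(x,2r)$ and $\gamma(x,r)\le CE(x,r)^{1/2}$. If $B_s(y)\subseteq B_r(x)$ and $s\ge r/20$, then $|\ub(y,s)-(u)_{B_r(x)}|\le C\gamma(x,r)$.
\item $\int_{B_r(x)}(u-\ub(x,r))_+f\le Cr^dE(x,2r)$.
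\item $\int_{B_r(x)}D(y,s)\,dy\le Cs^2\mu(B_{2r}(x))$ for $s\le r$.
\item $w\le C$. If $\sigma(x,r)\ge a>0$, then $w(x,r)\ge-C_a(1+E(x,2r))$.
\item $\gamma(x,r)\le C\int_r^R\sigma(x,s)\,rs^{-2}ds+C\frac rR\gamma(x,2R)$ for $r\le R/2$.
\item $\int_{B_r(x)}|\nabla u|^2\le2\int_{B_{2r}(x)}D(y,r)f(y)\,dy+Cr^d\gamma(x,4r)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta$ be a cut-off function between $B_r(x)$ and $B_{2r}(x)$. For (a) we test \eqref{eq} with $\eta$ and use the H\"older, Poincar\'e and trace inequalities. For (b) we test with $\eta^2(u-\ub(x,r))_+$ and use (a) and the Poincar\'e inequality. Part (c) follows from \eqref{ode} and Fubini's theorem.

(d) Since $u$ is superharmonic, Jensen's inequality gives $\sigma\ge C^{-1}e^w$. Thus $\dot w\le2-C^{-1}e^w$. As $w\to-\infty$ when $r\to0$, we get $w\le C$. If $\sigma(x,r)\ge a$ and $C_a$ is large, then the set $\{u+2\log r\le-C_a\}$ carries at most half of the mass of $B_r(x)$. On its complement $u-\ub(x,r)\ge-w(x,r)-C_a$, and we conclude by (b).

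(e) Let $v$ be the Newton potential of $f1_{B_R(x)}$. Then $\int_{B_R(x)}|\nabla v|\le CR\mu(B_R(x))$. Hence the gradient of the harmonic function $u-v$ is at most $C\gamma(x,2R)/R$ on $B_{R/2}(x)$. Moreover
\begin{equation*}
r^{1-n}\int_{B_r(x)}|\nabla v|\le Cr\int_{B_R(x)}\max\{r,|y-x|\}^{1-n}f(y)\,dy\le C\int_r^R\sigma(x,s)\frac{r\,ds}{s^2}+C\frac rR\sigma(x,R).
\end{equation*}

(f) Define $v$ in the same way with $R=2r$. As before $\int_{B_r(x)}|\nabla(u-v)|^2\le Cr^d\gamma(x,4r)^2$. Also $\int_{\R^n}|\nabla v|^2=\int_{B_{2r}(x)}vf$, and $v(y)\le D(y,r)+\Phi(r)\mu(B_{2r}(x))$ by \eqref{ode}.
\end{proof}

The stress-energy tensor $T=(\frac12|\nabla u|^2-f)I-\nabla u\otimes\nabla u$ satisfies
\begin{equation}\label{stress}
\operatorname{div}T=-f\,\nabla\log V.
\end{equation}

\begin{lemma}\label{Lpoh}
Fix $x$ and set $A(r)=\frac12E(x,r)-\sigma(x,r)$. Then $\dot A\ge-25$ and $A\ge-20$. For $r<R$,
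\begin{equation}\label{mono}
\int_r^R\dot w^2\,\frac{ds}s\le C+2(A+2w)(R)-2(A+2w)(r).
\end{equation}
\end{lemma}

\begin{proof}
Testing \eqref{stress} with $y-x$ on $B_r(x)$ gives the Pohozaev identity
\begin{equation*}
\dot A=\frac1{|\partial B_r|}\int_{\partial B_r(x)}(r\partial_ru)^2-2\sigma-\frac1{2\pi\omega r^d}\int_{B_r(x)}f\,(y-x)\cdot\nabla\log V\,dy.
\end{equation*}
The mean of $r\partial_ru$ on the sphere is $-\sigma$. Hence $\dot A\ge\sigma^2-(2+r)\sigma\ge\sigma^2-10\sigma\ge-25$. Wherever $A\le-20$ we have $\sigma\ge20$, and so $\dot A>0$. The inequality $A\le-20$ would thus persist at all smaller radii, whereas $A\to0$ as $r\to0$. Finally $\sigma^2-2\sigma=\dot w^2-2\dot w$ and $\sigma\le2+|\dot w|$. Therefore
\begin{equation*}
\dot A+2\dot w\ge\dot w^2-r\sigma\ge\tfrac12\dot w^2-Cr,
\end{equation*}
and integration gives \eqref{mono}.
\end{proof}

\section{Some estimates on the energy}\label{S3}

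In this section $u$ is defined near $\overline B_4$ and $H=1+E(0,4)$. We fix $\ep_0>0$ such that $\mu(B_2)\le\ep_0$ implies $\sigma(y,s)<1$ for all $y\in B_1$ and $s\in[\frac1{20},1]$. The first lemma shows that the local mass can reach the value $1$ for the first time only within $CH$ dyadic scales.

\begin{lemma}\label{Lfirst}
Suppose that $\mu(B_2)\le\ep_0$ and $y\in B_1$. Suppose that $\sigma(y,s)=1$ for some $s\le1$, and let $r$ be the largest such radius. Then
\begin{equation*}
\log\frac1r\le CH,\qquad E(y,s)\le CH\quad\text{for}~r\le s\le1,\qquad\ub(y,1)\ge-CH.
\end{equation*}
\end{lemma}

\begin{proof}
Put $t=\log(1/r)$ and $L=H+t$. We have $r<\frac1{20}$ and $\sigma(y,\cdot)\le1$ on $[r,1]$. By \eqref{ode} and Lemma \ref{Lpoh},
\begin{equation}\label{3a}
E(y,s)\le CL\quad\text{for}~r\le s\le1,\qquad w(y,1)-w(y,r)\ge t.
\end{equation}

\noindent\textbf{Step 1.} We find $y'\in B_r(y)$ and $r'\le r$ with $w(y',r')\ge-C-\log L$.

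Let $v$ be the rescaling of $u$ at $(y,r)$. In this step all quantities refer to $v$. Its mass is $2\pi\omega$ in $B_1$ and at most $C$ in $B_2$. By Lemma \ref{Lel}-(b),(d) and \eqref{3a}, at least half of the mass of $B_1$ lies in $\{-C\le v\le CL\}$. So for some integer $\lambda\ge-C$ the set $Z=B_1\cap\{\lambda\le v<\lambda+1\}$ has mass at least $1/(CL)$. Hence $|Z|\ge e^{-\lambda}/(CL)$. Let $\varrho^2=\delta e^{-\lambda}/L$, where $\delta=\delta(n)$ is small. Then $\varrho\le1$, and by Lemma \ref{Lel}-(c) the set $B_1\cap\{D(\cdot,\varrho)\ge1\}$ has volume less than $|Z|$. At a point of $Z$ outside this set,
\begin{equation*}
w(\cdot,\varrho)\ge\lambda-1+2\log\varrho\ge-C-\log L.
\end{equation*}

\noindent\textbf{Step 2.} We apply \eqref{mono} at $y'$ between $r'$ and $1$. Since $A\ge-20$ and $w\le C$,
\begin{equation*}
\int_r^1\dot w(y',s)^2\frac{ds}s\le CH+C\log L.
\end{equation*}
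On the other hand, \eqref{3a} and Lemma \ref{Lel}-(a) give $w(y',1)-w(y',r)\ge t-CL^{1/2}$. By the Cauchy--Schwarz inequality,
\begin{equation*}
(t-CL^{1/2})_+^2\le Ct\,(H+\log L).
\end{equation*}
As $L=H+t$, this forces $t\le CH$. The bound on $E$ now follows from \eqref{3a}. Finally $\ub(y,1)\ge w(y,r)\ge-CH$ by Lemma \ref{Lel}-(d).
\end{proof}

For the points where the local mass stays below $1$ we use a volume estimate. Let $G$ be the set of $y\in B_r(x)$ such that $\sigma(y,s)<1$ for all $s\le r$. On $G$ we have $D(y,r)\le D(y,e^{-j}r)+j$. So Lemma \ref{Lel}-(c) yields
\begin{equation}\label{vol}
\big|\{y\in G:D(y,r)\ge j+1\}\big|\le Ce^{-2j}r^2\mu(B_{2r}(x)),\qquad j\ge0.
\end{equation}

\begin{proposition}\label{Prel}
For $r\le1$,
\begin{equation}\label{rel}
\int_{B_r(x)}D(y,r)f(y)\,dy\le C\mu(B_{2r}(x))\big(1+E(x,4r)\big).
\end{equation}
Consequently, for $r\le\frac12$,
\begin{equation}\label{rel2}
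E(x,r)\le C\sigma(x,4r)\big(1+E(x,8r)\big)+C\gamma(x,4r)^2.
\end{equation}
\end{proposition}

\begin{proof}
Estimate \eqref{rel2} follows from Lemma \ref{Lel}-(f) and from \eqref{rel} at radius $2r$. To prove \eqref{rel} we may take $x=0$ and $r=1$. By Lemma \ref{Lel}-(a), $D(\cdot,1)\le(u-\ub(0,1))_++CH^{1/2}$ on $B_1$, and $\mu(B_1)\le CH^{1/2}$. So the left side of \eqref{rel} is at most $CH$ by Lemma \ref{Lel}-(b). This suffices if $\mu(B_2)>\ep_0$, and we now assume that $\mu(B_2)\le\ep_0$.

Since $\ub(y,1)=w(y,1)\le C$, we have $f\le Ce^{D(\cdot,1)}$. Hence \eqref{vol} gives
\begin{equation*}
\int_GD(\cdot,1)f\le\mu(B_1)+C\sum_{j\ge0}(j+2)e^{-j}\mu(B_2)\le C\mu(B_2).
\end{equation*}
To each $y\in B_1\setminus G$ we attach the radius of Lemma \ref{Lfirst}. By Vitali's lemma there are disjoint balls $B_{r_i}(y_i)$ of this kind such that the balls $B^i=B_{5r_i}(y_i)$ cover $B_1\setminus G$. We have $\mu(B^i)\le Cr_i^d$ and $\ub(y_i,5r_i)-\ub(y_i,1)\le\log(1/r_i)\le CH$. Therefore
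\begin{equation*}
D(\cdot,1)\le(u-\ub(y_i,5r_i))_++CH\quad\text{on}~B^i\cap B_1.
\end{equation*}
By Lemma \ref{Lel}-(b) and Lemma \ref{Lfirst},
\begin{equation*}
\int_{B^i\cap B_1}D(\cdot,1)f\le CHr_i^d\le CH\mu(B_{r_i}(y_i)).
\end{equation*}
Summing over $i$ completes the proof.
\end{proof}

\begin{lemma}\label{Lclear}
There is a constant $C_1$ such that, if $\mu(B_2)\le\ep_0$ and $(u)_{B_4}\le-C_1H$, then $D(\cdot,1)\le C$ on $B_{1/2}$.
\end{lemma}

\begin{proof}
If $C_1$ is large, then Lemma \ref{Lel}-(a) and the last inequality of Lemma \ref{Lfirst} show that $\sigma(y,s)<1$ for all $y\in B_1$ and $s\le1$. Let $x\in B_{1/2}$ and $r\le\frac12$. On $B_r(x)$ we have $\ub(\cdot,r)\le C+\log(1/r)$, and \eqref{vol} gives $\int_{B_r(x)}e^{D(\cdot,r)}\le Cr^n$. Thus $\mu(B_r(x))\le Cr^{n-1}$, that is, $\sigma(x,r)\le Cr$. We conclude by \eqref{ode}.
\end{proof}

\section{The structure of the limit measures}\label{S4}

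We use the following facts on a stationary rectifiable $d$-varifold with weight $\nu$, see \cite[\S\S17--19 and \S41]{Si}. The ratio $\nu(B_r(x))/(\omega r^d)$ is nondecreasing in $r$. Its limit $\Theta(x)$ as $r\to0$ is upper semicontinuous and locally bounded, and $\nu=\Theta\,\Hd\llcorner\Sigma$ with $\Sigma=\{\Theta>0\}$. If the ratio at $x$ is constant, then the varifold is a cone with vertex $x$. If $\nu$ is supported in a $d$-plane, then $\Theta$ is locally constant on that plane. For every convex function $\psi\ge0$,
\begin{equation}\label{mv}
\Theta(x)\psi(x)\le\frac1{\omega r^d}\int_{B_r(x)}\psi\,d\nu.
\end{equation}
None of these facts requires a lower bound for $\Theta$. In general $\Sigma$ need not be closed.

\begin{definition}
Let $u_k$ satisfy \eqref{eq} and \eqref{norm} on domains which eventually contain each compact subset of an open set $U$, and let $N_k\to+\infty$. We call $(u_k,N_k)$ a \emph{concentrating sequence} in $U$, with limit $(\mu,\nu)$, if $\nabla u_k$ is bounded in $L^1_{\rm loc}(U)$ and
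\begin{equation*}
f_k\,dx\rightharpoonup\mu,\qquad N_k^{-1}|\nabla u_k|^2dx\rightharpoonup\nu
\end{equation*}
as Radon measures on $U$.
\end{definition}

\begin{proposition}\label{Pvar}
There is $\ep_1=\ep_1(n)>0$ such that, for every concentrating sequence, $\nu=\Theta\,\Hd\llcorner\Sigma$ is the weight of a stationary rectifiable $d$-varifold and $\mu\ge\ep_1\Hd\llcorner\Sigma$.
\end{proposition}

\begin{proof}
Since $f_k/N_k\to0$ in $L^1_{\rm loc}$, we have $2T_k/N_k\rightharpoonup\mathcal A\nu$. Here $\mathcal A$ is symmetric, $-I\le\mathcal A\le I$ and $\operatorname{tr}\mathcal A=d$. By \eqref{stress}, $\operatorname{div}(\mathcal A\nu)=0$. The theorem of Ambrosio--Soner \cite[Theorem 3.8]{AS} states that such a measure $\nu$ is the weight of a stationary rectifiable $d$-varifold, provided its upper $d$-density is positive $\nu$-almost everywhere.

Dividing \eqref{rel2} by $N_k$ and passing to the limit, we get for small $r$
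\begin{equation*}
\nu(B_r(x))\le Cr^{-d}\mu(B_{5r}(x))\,\nu(B_{9r}(x)).
\end{equation*}
For $\nu$-almost every $x$ there are arbitrarily small $r$ with $0<\nu(B_{9r}(x))\le2\cdot9^n\nu(B_r(x))$. Otherwise $\nu(B_r(x))=o(r^n)$, and this happens only on a $\nu$-null set. Hence $\nu$ is carried by a Borel set $S$ on which the upper $d$-density of $\mu$ is at least $1/C$. By the density theorems \cite[\S3]{Si}, $\mu\ge\ep_1\Hd\llcorner S$. In particular $S$ has locally finite $\Hd$ measure, so the points of $S$ where $\nu$ has zero upper $d$-density form a $\nu$-null set. Thus the theorem quoted above applies. Finally $\nu(\Sigma\setminus S)=0$ implies $\Hd(\Sigma\setminus S)=0$.
\end{proof}

We \emph{define} $\theta_n$ as the largest constant such that
\begin{equation}\label{thetan}
\mu\ge\theta_n\,\Hd\llcorner\Sigma\quad\text{for every concentrating sequence.}
\end{equation}
Proposition \ref{Pvar} and the example \eqref{bubble} show that $0<\theta_n\le8\pi$. This constant is attained by a flat configuration.

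\begin{lemma}\label{Lext}
There is a concentrating sequence in $B_4$ with $\mu=\theta_n\Hd\llcorner P$ and $\nu=\Hd\llcorner P$.
\end{lemma}

\begin{proof}
Given $\eta\in(0,1)$, take a concentrating sequence for which \eqref{thetan} fails with $\theta_n+\eta$ in place of $\theta_n$. Write $\mu=\theta\,\Hd\llcorner\Sigma+\mu'$, where $\mu'$ is singular with respect to $\Hd\llcorner\Sigma$. At $\Hd$-almost every $x\in\Sigma$ the $d$-density of $\mu'$ vanishes and, as $r\to0$,
\begin{equation*}
r^{-d}\mu(x+r\,\cdot)\rightharpoonup\theta(x)\Hd\llcorner T_x\Sigma,\qquad
r^{-d}\nu(x+r\,\cdot)\rightharpoonup\Theta(x)\Hd\llcorner T_x\Sigma.
\end{equation*}
Choose such a point with $\theta_n\le\theta(x)<\theta_n+\eta$, and rotate so that $T_x\Sigma=P$. Lemma \ref{Lel}-(e), with $R$ fixed, gives
\begin{equation*}
\limsup_{r\to0}\limsup_{k\to\infty}\gamma_k(x,4r)\le C\theta(x)\le C.
\end{equation*}
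We rescale $u_k$ at $(x,r)$ and replace $N_k$ by $\Theta(x)N_k$. A diagonal sequence, in which first $k\to\infty$, then $r\to0$ and then $\eta\to0$, has the required properties.
\end{proof}

\section{Local mass on the concentration set}\label{S5}

\begin{definition}\label{Dflat}
A Radon measure $\lambda$ is \emph{$\xi$-flat} if there is $b>0$ such that
\begin{equation*}
\Big|\,b^{-1}\int\phi\,d\lambda-\int_P\phi\,d\Hd\Big|\le\xi
\end{equation*}
for every $1$-Lipschitz function $\phi$ which vanishes outside $B_4$.
\end{definition}

Let $\zeta\in(0,\frac14)$ be the constant of Theorem \ref{Tclass}. We fix $\xi\in(0,\zeta]$ so small that the following two statements hold. Every $\xi$-flat measure satisfies
\begin{equation}\label{doub}
b/C\le\lambda(B_{1/2})\le\lambda(B_3)\le Cb.
\end{equation}
If $a\perp P$ and $\Hd\llcorner(P+a)$ is $\xi$-flat, then $|a|<\zeta$.

\begin{proposition}\label{Pgap}
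$\theta_n>4\pi$.
\end{proposition}

\begin{proof}
Suppose that $\theta_n\le4\pi$, and let $u_k$ be the sequence of Lemma \ref{Lext}. In this proof the constants may depend on the sequence, but not on $k$.
\medskip

\noindent\textbf{Step 1. Selection of a transversal plane.} For $p\in B_2^d$ set $m_k(p)=\int_{B_1^2}f_k(p,z)\,dz$. Then $m_k\,dp\rightharpoonup\theta_n\,dp$, with bounded total mass. Let
\begin{equation*}
-\Delta U_k=m_k-\theta_n\quad\text{in}~B_2^d,\qquad U_k=0\quad\text{on}~\partial B_2^d.
\end{equation*}
Then $U_k\in C^2(B_2^d)$ and $U_k\to0$ in $L^1$. In particular $U_k(q_k)\to0$ for some points $q_k\to0$. Since $\Delta U_k\le\theta_n$, the mean value inequality gives $\liminf_k\min_{|p|\le1}U_k\ge0$. Hence, if $\ep_k\to0^+$ slowly enough, the minimum of $U_k+\frac{\ep_k}{2d}|p|^2$ on $\{|p|\le1\}$ is attained at points $p_k\to0$.

Put $\alpha_k=\theta_n+\ep_k$, and let $M_k(s)$ be the mean of $m_k$ on $B_s^d(p_k)$. The function just minimized has Laplacian $\alpha_k-m_k$, and its spherical means about $p_k$ are not smaller than its value at $p_k$. Therefore
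\begin{equation}\label{sel}
m_k(p_k)\le\alpha_k,\qquad I_k(R):=\int_0^R(M_k(s)-\alpha_k)\,s\,ds\le0\quad\text{for}~R\le\tfrac12.
\end{equation}
Also $I_k(R)\ge-\alpha_kR^2/2$. An integration by parts now gives, for $r<R\le\frac12$,
\begin{equation}\label{sel2}
\int_r^R(M_k(s)-\alpha_k)\frac{ds}s=\frac{I_k(R)}{R^2}-\frac{I_k(r)}{r^2}+2\int_r^R\frac{I_k(s)}{s^3}ds\le\frac{\alpha_k}2.
\end{equation}
Since $s^dM_k(s)$ is nondecreasing, \eqref{sel} implies that $M_k(s)\le C$ for $s\le\frac14$. Let $\Pi_k=\{p_k\}\times B^2_{1/2}$. Using Lemma \ref{Lel}-(e) we obtain
\begin{equation}\label{slice}
\sigma_k(x,s)\le\frac{M_k(s)}{2\pi}\le C,\qquad\gamma_k(x,s)\le C\qquad\text{for}~x\in\Pi_k,~s\le\tfrac18.
\end{equation}

\noindent\textbf{Step 2. Descent along the plane.} Let $s_j=2^{-j}$. By a \emph{chain} we mean points $x_5,\dots,x_J\in\Pi_k$ such that $x_5=(p_k,0)$, $|x_{j+1}-x_j|\le\zeta s_j$, and for every $j$
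\begin{equation}\label{chain}
|\nabla u_k(x_j+s_jy)|^2dy~\text{is $\xi$-flat},\qquad\sigma_k(x_j,s_j)\ge\frac{\theta_n}{4\pi}.
\end{equation}
The bound on the steps keeps every chain inside $\{p_k\}\times B^2_{1/4}$. For fixed $J$, the constant sequence is a chain when $k$ is large. For fixed $k$ the lengths of chains are bounded, because $\sigma_k(x,s)\le C_ks^2$. Take a chain with maximal $J=J_k$. Then $J_k\to\infty$. Let $v_k$ be the rescaling of $u_k$ at $(x_J,s_J)$, and put $N_k'=\int_{B_3}|\nabla v_k|^2$. Along a subsequence one of two cases occurs.
\medskip

\noindent\textbf{Case (1).} $N_k'\to+\infty$. The balls $B_{3s_j}(x_j)$ are nested, and $B_{s_j}(x_{j-1})\subseteq B_{3s_j}(x_j)$. So by \eqref{doub} the energies of $u_k$ in two consecutive balls $B_{3s_j}(x_j)$ are comparable. Hence $\int_{B_{2^i}}|\nabla v_k|^2\le C^iN_k'$ for each fixed $i$ and large $k$. In view of \eqref{slice}, a subsequence of $(v_k,N_k')$ is concentrating in $\R^n$. Denote its limit by $(\mu',\nu')$, and write $\nu'=\Theta'\Hd\llcorner\Sigma'$.

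For $i\ge0$ let $y_i$ be a limit of $(x_{J-i}-x_J)/s_J$. Then $|y_i|\le2^{i+1}\zeta$, and $\nu'(y_i+2^i\,\cdot)$ is $\xi$-flat by \eqref{chain} and \eqref{doub}. By \eqref{thetan} and lower semicontinuity,
\begin{equation*}
\theta_n\Hd(\Sigma'\cap\{|p|<s\})\le\mu'(\{|p|<s\})\le\omega s^d\liminf_{k\to\infty}M_k(s_Js).
\end{equation*}
Since $\alpha_k\to\theta_n$, \eqref{sel} and Fatou's lemma show that $\Sigma'$ satisfies \eqref{area}. By Theorem \ref{Tclass}, $\nu'$ is a positive multiple of $\Hd\llcorner(P+a)$ for some $a\perp P$. As $\nu'$ is $\xi$-flat, $|a|<\zeta$. By \eqref{thetan} we also have $\mu'\ge\theta_n\Hd\llcorner(P+a)$. So for large $k$ the point $x_{J+1}=x_J+s_Ja$ satisfies \eqref{chain}. This contradicts the maximality of $J$.
\medskip

\noindent\textbf{Case (2).} $N_k'$ is bounded. By \eqref{chain} and Lemma \ref{Lel}-(d), $w_k(x_J,s_J)\ge-C$. Fix $R>1$, and let $s_J\le s\le Rs_J$ with $k$ large. Our assumption $\theta_n\le4\pi$ gives $\alpha_k-4\pi\le\ep_k$. Hence \eqref{ode}, \eqref{slice} and \eqref{sel2} yield
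\begin{equation*}
w_k(x_J,s)\ge w_k(x_J,s_J)-\frac1{2\pi}\int_{s_J}^s(M_k(\tau)-4\pi)\frac{d\tau}\tau\ge-C-\frac{\ep_k}{2\pi}\log R.
\end{equation*}
Let $y\in\Pi_k$ with $|y-x_J|=s$. By superharmonicity, Lemma \ref{Lel}-(a) and \eqref{slice},
\begin{equation*}
u_k(y)\ge\ub_k(y,s)\ge\ub_k(x_J,s)-C\ge-2\log s-C-\frac{\ep_k}{2\pi}\log R.
\end{equation*}
We integrate $f_k$ over the annulus $s_J\le|y-x_J|\le Rs_J$ of $\Pi_k$ and use the first inequality of \eqref{sel}. This gives
\begin{equation*}
\alpha_k\ge m_k(p_k)\ge C^{-1}R^{-\ep_k/2\pi}\log R,
\end{equation*}
where $C$ is independent of $R$. Letting $k\to\infty$ and then $R\to\infty$, we reach a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T1} and Theorem \ref{T2}}\label{S6}

The gap $\theta_n>4\pi$ prevents the energy from being large over many scales.

\begin{proposition}\label{Pdepth}
There is $K_0=K_0(n)\ge1$ with the following property. Suppose that $u$ satisfies \eqref{eq} and \eqref{norm} near $\overline B_2(y)$, and set
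\begin{equation*}
Q=1+|\ub(y,1)|+\gamma(y,2)+\log(1+E(y,2)).
\end{equation*}
Then $E(y,e^{-t})\le K_0t$ for every $t\ge K_0Q$.
\end{proposition}

\begin{proof}
Otherwise there are solutions $u_k$ and numbers $t=t_k\ge kQ_k$ with $E_k(y,e^{-t})>kt$. We omit $y$, and mostly $k$, from the notation. Let $\ell$ be the probability measure $dr/(tr)$ on $[e^{-t},1]$.
\medskip

\noindent\textbf{Step 1. Choice of a scale.} Since $w\le C$ and $Q=o(t)$, \eqref{ode} gives
\begin{equation}\label{6a}
\int\sigma\,d\ell=\frac{\ub(e^{-t})-\ub(1)}t\le2+o(1).
\end{equation}
By Lemma \ref{Lel}-(e) with $R=1$, and Fubini's theorem,
\begin{equation}\label{6b}
\int_{\{r\le1/8\}}\gamma(4r)\,d\ell\le C.
\end{equation}
From \eqref{6a} we also get $\sigma(e^{-t})\le C\int_{e^{-t}}^{2e^{-t}}\sigma\,\frac{dr}r\le Ct$. So $A(e^{-t})\ge kt/4$ for large $k$. By Lemma \ref{Lpoh} the function
\begin{equation*}
F(r)=A(r)+25\log(re^t)
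\end{equation*}
is nondecreasing. Thus $F\ge kt/4$ on $[e^{-t},1]$, and $A/F\to1$ uniformly there. Moreover $\log F(1)\le\log(CE(2)+25t)=o(t)$. For fixed $R$, the integral of $\log(F(Rr)/F(r/R))$ over $[Re^{-t},1/R]$ with respect to $\ell$ is at most $2t^{-1}\log R\,\log F(1)$, which tends to $0$. We can therefore find $R_k\to\infty$, and sets of $\ell$-measure $1-o(1)$ in $[R_ke^{-t},1/R_k]$, on which $F(R_kr)/F(r/R_k)\to1$ uniformly.

By Proposition \ref{Pgap} we may fix $\beta$ with $2<\beta<\theta_n/2\pi$. By \eqref{6a}, $\ell(\{\sigma\le\beta\})\ge1-2/\beta-o(1)$. Together with \eqref{6b}, this gives radii $r_k$ such that
\begin{equation*}
\sigma(r_k)\le\beta,\qquad\gamma(4r_k)\le C,\qquad F(R_kr_k)/F(r_k/R_k)\to1.
\end{equation*}

\noindent\textbf{Step 2. The limit at this scale.} Let $v_k$ be the rescaling of $u_k$ at $(y,r_k)$, and let $N_k=F(r_k)\to\infty$. For fixed $s\in(0,2]$ we have $\sigma(sr_k)\le Cs^{-d}$. Hence
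\begin{equation*}
E(sr_k)=2A(sr_k)+2\sigma(sr_k)=(2+o(1))N_k.
\end{equation*}
So a subsequence of $(v_k,N_k)$ is concentrating in $B_2$, and its limit satisfies $\nu(B_s)=4\pi\omega s^d$ for all $s<2$. The limit varifold is thus a cone with $\Theta(0)=4\pi$. Its density is constant on rays and upper semicontinuous, so $\Theta\le4\pi$. It follows that $\Hd(\Sigma\cap B_1)\ge\omega$. By \eqref{thetan},
\begin{equation*}
\theta_n\omega\le\mu(B_1)\le2\pi\omega\liminf_{k\to\infty}\sigma(r_k)\le2\pi\omega\beta.
\end{equation*}
This contradicts the choice of $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
\textbf{Step 1.} Suppose first that $u$ satisfies \eqref{eq} and \eqref{norm} near $\overline B_8$. We claim that
\begin{equation}\label{6c}
E(0,1)\le C\gamma(0,8)\,Q_0,\qquad Q_0=1+|(u)_{B_8}|+\gamma(0,8)+\log(1+E(0,8)).
\end{equation}
By Lemma \ref{Lel}-(a), at every $y\in B_2$ the quantity $Q$ of Proposition \ref{Pdepth} is at most $C_2Q_0$. Let $t=K_0C_2Q_0$ and $s=e^{-t}/4$. Then $E(y,4s)\le K_0t$ on $B_2$. We cover $B_2$ by balls of radius $s$, centered in $B_2$, whose doubles have bounded overlap. Summing \eqref{rel} over these balls gives
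\begin{equation*}
\int_{B_2}D(\cdot,s)f\le Ct\mu(B_3).
\end{equation*}
Since $w\le C$, we also have $D(y,1)-D(y,s)=\ub(y,s)-\ub(y,1)\le Ct$ on $B_2$. As $\mu(B_3)\le C\gamma(0,8)$, the claim follows from Lemma \ref{Lel}-(f).
\medskip

\noindent\textbf{Step 2.} Now let $u$ satisfy \eqref{hyp}, and let the constants depend also on $\Lambda,K,\Omega$. Take an open set $\Omega'$ with $K\subseteq\Omega'\Subset\Omega$. Testing \eqref{eq} with a cut-off function and using (ii) of \eqref{hyp}, we bound the mass near $\overline{\Omega'}$. The usual potential estimate then gives $\int_{\Omega'}|\nabla u|\le C$. Set
\begin{equation*}
\varrho(x)=\tfrac1{32}\min\{\operatorname{dist}(x,\partial\Omega'),\Lambda^{-1}\},\qquad X=\sup_{x\in\Omega'}\varrho(x)^{2n}E(x,\varrho(x))<\infty.
\end{equation*}
Write $\varrho=\varrho(x)$. The ball $B_{8\varrho}(x)$ is covered by $C$ balls $B_{\varrho(x')}(x')$ with $\varrho(x')$ comparable to $\varrho$. So $E(x,8\varrho)\le CX\varrho^{-2n}$. We normalize $V$ as in Section \ref{S2} and apply \eqref{6c} to the rescaling at $(x,\varrho)$. Its mean on $B_8$ is at most $|c|+C\varrho^{-n}$ in absolute value, and $\gamma(x,8\varrho)\le C\varrho^{1-n}$. Hence
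\begin{equation*}
E(x,\varrho)\le C\varrho^{1-n}\big(|c|+\varrho^{-n}+\log(1+X)\big).
\end{equation*}
Thus $X\le C(1+|c|+\log(1+X))$, and so $X\le C(1+|c|)$. This bounds $\int_K|\nabla u|^2$ for every compact $K$. The bound for $\int_Kfu_+$ then follows from Lemma \ref{Lel}-(b), since $\ub(x,r)\le C$ on balls of a fixed small radius by Lemma \ref{Lel}-(d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Lemma \ref{Lel}-(a),(d), $c_k$ is bounded from above. So there are two cases.
\medskip

\noindent\textbf{Case (a).} $c_k$ is bounded. By Theorem \ref{T1}, $u_k$ is bounded in $H^1_{\rm loc}$ and $f_k$ is locally equi-integrable. Along a subsequence, $u_k$ converges almost everywhere and $V_k$ converges locally uniformly. Hence $f_k$ converges in $L^1_{\rm loc}$.
\medskip

\noindent\textbf{Case (b).} $c_k\to-\infty$. By Theorem \ref{T1} we may assume that $f_k\,dx\rightharpoonup\mu$ and $|c_k|^{-1}|\nabla u_k|^2dx\rightharpoonup\nu$. After the local normalization of Section \ref{S2}, $(u_k,|c_k|)$ is a concentrating sequence. So $\nu=\Theta\,\Hd\llcorner\Sigma$ is the weight of a stationary rectifiable varifold in $\Omega$, and $\mu\ge\theta_n\Hd\llcorner\Sigma$.

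For $0\le\eta\in C_c^\infty(\Omega)$ we have
\begin{equation*}
\int\eta|\nabla u_k|^2=|c_k|\int\eta f_k+\int\eta u_kf_k+\frac12\int(u_k-c_k)^2\Delta\eta.
\end{equation*}
The middle term on the right is bounded from below. The last term is $o(|c_k|)$, because $|c_k|^{-1/2}(u_k-c_k)$ is bounded in $H^1_{\rm loc}$ and tends to $0$ in $L^1$. Hence $\mu\le\nu$, and so $\mu=\theta\,\Hd\llcorner\Sigma$ with $\theta_n\le\theta\le\Theta$ almost everywhere on $\Sigma$. By upper semicontinuity, $\Theta\ge\theta_n$ on the whole support of $\nu$. Thus $\Sigma$ equals this support, and it is relatively closed.

Let $\overline B_{4r}(x)\subseteq\Omega\setminus\Sigma$ with $r$ small. Then $\mu_k(B_{2r}(x))\to0$, $E_k(x,4r)=o(|c_k|)$ and $(u_k)_{B_{4r}(x)}=c_k+O(1)$. Lemma \ref{Lclear} and \eqref{ode} give $0\le u_k-\ub_k(\cdot,r)\le C$ on $B_{r/2}(x)$. By Lemma \ref{Lel}-(a), $u_k-c_k$ is bounded there. Finally, no subsequence of $u_k$ is bounded from above near a point of $\Sigma$, since $\mu$ is singular and nonzero in each of its neighborhoods. So $\Sigma$ is the blow-up set. The inequality $\theta_n>4\pi$ is Proposition \ref{Pgap}.
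\end{proof}

\section{Blow-up analysis for the Gelfand problem and the mean field equation}\label{S7}

\begin{proof}[Proof of Corollary \ref{C1}]
Green's representation formula bounds $v_k$ in $L^1(\Omega)$. So \eqref{hyp} holds with $c_k=\log\lambda_k\to-\infty$, and Theorem \ref{T2}-(b) applies. Let $\Sigma'\subseteq\Sigma$ be compact and relatively open. Test the stationarity with a vector field which equals $x$ near $\Sigma'$ and vanishes near $\Sigma\setminus\Sigma'$. This gives $\nu(\Sigma')=0$, so $\Sigma'$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose that $v_k$ solves \eqref{mf} with $\rho_k\le\rho_0$ and $\|v_k\|_{H^1}\to\infty$. By Green's formula, $v_k$ is bounded in $L^1(M)$. We lift $v_k$ to $\R^n$ and set
\begin{equation*}
c_k=\log\frac{\rho_k}{\int_Mhe^{v_k}},\qquad\psi_k=\frac{\rho_k|x|^2}{2n|M|},\qquad u_k=v_k+c_k-\psi_k,\qquad V_k=he^{\psi_k}.
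\end{equation*}
Then \eqref{eq} and \eqref{hyp} hold on every ball, and we apply Theorem \ref{T2} on a large one. Alternative (a) is excluded. So is alternative (b) with $\Sigma=\emptyset$, because $v_k$ would then be bounded in $L^\infty$, and hence in $H^1$. Thus $\Sigma\ne\emptyset$.

Since $\nabla\psi_k$ is locally bounded, $\nu$ is periodic. So $\Theta$ attains its maximum at some point $x\in\Sigma$. By monotonicity,
\begin{equation*}
\Theta(x)\,\omega\,i_M^d\le\nu(B_{i_M}(x))\le\Theta(x)\,\Hd(\Sigma\cap B_{i_M}(x)).
\end{equation*}
The ball $B_{i_M}(x)$ embeds in $M$. Therefore $\rho_0\ge\mu(B_{i_M}(x))\ge\theta_n\omega\,i_M^d$, a contradiction.
\end{proof}

\section{Appendix: a classification result}

Allard's regularity theorem assumes a lower bound for the multiplicity. Such a bound is not available in Section \ref{S5}, and we replace it by an upper bound for the area of $\Sigma$. Flatness is understood as in Definition \ref{Dflat}.

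\begin{theorem}\label{Tclass}
There is $\zeta=\zeta(n)\in(0,\frac14)$ with the following property. Let $\nu=\Theta\,\Hd\llcorner\Sigma$ be the weight of a stationary rectifiable $d$-varifold in $\R^n$, where $\Sigma=\{\Theta>0\}$. Suppose that for each integer $i\ge0$ the measure $\nu(y_i+2^i\,\cdot)$ is $\zeta$-flat for some $y_i$ with $|y_i|\le2^{i+1}\zeta$. Suppose also that
\begin{equation}\label{area}
\int_0^R\left(\frac{\Hd(\Sigma\cap\{|p|<s\})}{\omega s^d}-1\right)s\,ds\le0\quad\text{for all}~R>0.
\end{equation}
Then $\nu$ is a positive multiple of $\Hd\llcorner(P+a)$ for some $a\perp P$.
\end{theorem}

\begin{proof}
Define
\begin{equation*}
Y(r)=\min_L\frac1{r^2\nu(B_r)}\int_{B_r}\operatorname{dist}(x,L)^2d\nu\le1,
\end{equation*}
where $L$ ranges over the affine $d$-planes. We claim that, for a suitable dyadic number $\kappa\le\frac18$ and for $\zeta$ small,
\begin{equation}\label{decay}
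Y(2\kappa r)\le\tfrac12Y(2r),\qquad r=2^i,~i\ge0.
\end{equation}
Iterating \eqref{decay} from arbitrarily large scales gives $Y(2^i)=0$ for all $i\ge0$. By the constancy theorem, $\nu$ is then a multiple of $\Hd$ on a plane, and \eqref{area} forces this plane to be parallel to $P$.

Fix $\kappa$, and suppose that \eqref{decay} fails for a sequence $\zeta_j\to0$. After dilating and multiplying by constants, we obtain weights $\nu_j\rightharpoonup\Hd\llcorner P$ in $B_4$ which satisfy \eqref{area} and $Y_j(2\kappa)>\frac12Y_j(2)$.
\medskip

\noindent\textbf{Step 1. The multiplicity is close to one on most of $\Sigma_j$.} By monotonicity, $\Theta_j\le1+\eta_j$ on $B_3$ for some $\eta_j\to0$. The measure $\chi_j=(1+\eta_j-\Theta_j)\Hd\llcorner(\Sigma_j\cap B_3)$ is nonnegative. By \eqref{area} and dominated convergence,
\begin{equation*}
\int_0^3\chi_j(B_s)s^{1-d}ds\le\int_0^3\big((1+\eta_j)\omega s^d-\nu_j(B_s)\big)s^{1-d}ds\to0.
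\end{equation*}
So $\chi_j(B_2)\to0$. After enlarging $\eta_j\to0$, the set $Z_j=\Sigma_j\cap B_2\cap\{\Theta_j<1-\eta_j\}$ satisfies $\Hd(Z_j)\to0$, and hence $\nu_j(Z_j)\to0$. We call the other points of $\Sigma_j\cap B_2$ \emph{good}. By monotonicity, limits of good points lie in $P$. Conversely, every point of $P\cap B_1$ is a limit of good points.
\medskip

\noindent\textbf{Step 2. Harmonic approximation.} Let $L_j$ be optimal for $Y_j(2)$, and put $\ep_j^2=\int_{B_2}\operatorname{dist}(x,L_j)^2d\nu_j$. Then $0<\ep_j\to0$, and $L_j=\{z=l_j(p)\}$ with affine maps $l_j\to0$. The affine maps $g_j=(z-l_j(p))/\ep_j$ satisfy $\int_{B_2}|g_j|^2d\nu_j\le2$ for large $j$. So we may assume that $g_j\nu_j\rightharpoonup g\,\Hd\llcorner P$ in $B_2$, with $\|g\|_{L^2}^2\le2$. By \eqref{mv}, $\Theta_j|g_j|^2\le C$ on $B_1$. Hence
\begin{equation}\label{bad}
\int_{Z_j\cap B_1}|g_j|^2d\nu_j\le C\Hd(Z_j)\to0.
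\end{equation}

Let $x_j\in B_1$ be good points with $x_j\to x$, and let $s<1$. Let $\varphi_j$ be a component of $g_j$ or of $-g_j$, and let $\varphi$ be the corresponding component of $g$ or $-g$. For $b>0$ we apply \eqref{mv} to the convex function $(b+\varphi_j)_+$, which is at most $b+\varphi_j+\varphi_j^2/b$. This gives
\begin{equation*}
(1-\eta_j)(b+\varphi_j(x_j))\le\frac1{\omega s^d}\int_{B_s(x_j)}(b+\varphi_j)\,d\nu_j+\frac2{b\,\omega s^d}.
\end{equation*}
Letting $j\to\infty$ and then $b\to\infty$, we see that $\limsup_j\varphi_j(x_j)$ is at most the mean of $\varphi$ on $P\cap B_s(x)$. Using both signs, we conclude that $g_j(x_j)$ converges to the mean of $g$ on $P\cap B_s(x)$, for every $s<1$. These means are therefore independent of $s$. So $g$ is harmonic in $P\cap B_1$, and $g_j(p,z)-g(p)\to0$ uniformly on the good points of $B_{1/2}$.

Let $l$ be the first order Taylor polynomial of $g$ at $0$. By \eqref{bad} and the interior estimates for $g$,
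\begin{equation*}
\int_{B_{2\kappa}}|g_j-l(p)|^2d\nu_j\to\int_{P\cap B_{2\kappa}}|g-l|^2d\Hd\le C\kappa^{d+4}.
\end{equation*}
Using the plane $\{z=l_j(p)+\ep_jl(p)\}$ as a competitor, we get $Y_j(2\kappa)\le C\kappa^2Y_j(2)$ for large $j$, where $C=C(n)$. This is a contradiction if $\kappa$ was chosen with $C\kappa^2\le\frac12$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} O. Agudelo and A. Pistoia, Boundary concentration phenomena for the higher-dimensional Keller--Segel system, \emph{Calc. Var. Partial Differential Equations} 55 (2016), arXiv:1603.06445.

\bibitem{All} W. K. Allard, On the first variation of a varifold, \emph{Ann. of Math.} 95 (1972), 417--491.

\bibitem{AS} L. Ambrosio and H. M. Soner, A measure theoretic approach to higher codimension mean curvature flows, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 25 (1997), 27--49.

\bibitem{BLO} D. Bartolucci, F. Leoni and L. Orsina, Uniform estimates and blow-up analysis for the Emden exponential equation in any dimension, \emph{Commun. Contemp. Math.} 9 (2007), 163--182.

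\bibitem{BBO} F. Bethuel, H. Brezis and G. Orlandi, Asymptotics for the Ginzburg--Landau equation in arbitrary dimensions, \emph{J. Funct. Anal.} 186 (2001), 432--520.

\bibitem{BLS} H. Brezis, Y. Y. Li and I. Shafrir, A sup+inf inequality for some nonlinear elliptic equations involving exponential nonlinearities, \emph{J. Funct. Anal.} 115 (1993), 344--358.

\bibitem{BM} H. Brezis and F. Merle, Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions, \emph{Comm. Partial Differential Equations} 16 (1991), 1223--1253.

\bibitem{CWYZ} L. Cui, J.-C. Wei, W. Yang and L. Zhang, The blow-up analysis on $\mathbf B_2^{(1)}$ affine Toda system: Local mass and affine Weyl group, arXiv preprint, 2022.

\bibitem{DL} F. Da Lio, Partial regularity for stationary solutions to Liouville-type equation in dimension 3, \emph{Comm. Partial Differential Equations} 33 (2008), 1890--1910.

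\bibitem{DH} F. Da Lio and A. Hyder, Blow-up analysis of stationary solutions to a Liouville-type equation in 3-D, arXiv:2303.04464.

\bibitem{DGS} G. De Philippis, C. Gasparetto and F. Schulze, A short proof of Allard's and Brakke's regularity theorems, arXiv:2306.02490.

\bibitem{FWWW} H. Fu, K. Wang, W. Wang and K. Wu, Small-energy regularity for stationary weak solutions of the Liouville equation, arXiv:2609.26026.

\bibitem{JL} D. D. Joseph and T. S. Lundgren, Quasilinear Dirichlet problems driven by positive sources, \emph{Arch. Rational Mech. Anal.} 49 (1973), 241--269.

\bibitem{Li} Y. Y. Li, Harnack type inequality: the method of moving planes, \emph{Comm. Math. Phys.} 200 (1999), 421--444.

\bibitem{LS} Y. Y. Li and I. Shafrir, Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two, \emph{Indiana Univ. Math. J.} 43 (1994), 1255--1270.

\bibitem{LWZ} C.-S. Lin, J.-C. Wei and L. Zhang, Classification of blowup limits for $SU(3)$ singular Toda systems, \emph{Anal. PDE} 8 (2015), 807--837.

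\bibitem{LR} F.-H. Lin and T. Rivi\`ere, Complex Ginzburg--Landau equations in high dimensions and codimension two area minimizing currents, \emph{J. Eur. Math. Soc.} 1 (1999), 237--311.

\bibitem{Sh} I. Shafrir, A sup+inf inequality for the equation $-\Delta u=Ve^u$, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 315 (1992), 159--164.

\bibitem{Si} L. Simon, \emph{Lectures on Geometric Measure Theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, Canberra, 1983.

\bibitem{WYZ} J. Wei, D. Ye and F. Zhou, Bubbling solutions for an anisotropic Emden--Fowler equation, \emph{Calc. Var. Partial Differential Equations} 28 (2007), 217--247.

\bibitem{YZ} D. Ye and F. Zhou, A generalized two dimensional Emden--Fowler equation with exponential nonlinearity, \emph{Calc. Var. Partial Differential Equations} 13 (2001), 141--158.

\end{thebibliography}

\end{document}
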